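\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{question}[thm]{Open Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hu}{\overline{H}}
\newcommand{\Hl}{\underline{H}}
\newcommand{\bo}{\partial\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\CC}{\mathcal{C}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\med}{med}

\begin{document}

\title[Universality of $p$-harmonic measure]{Universality of $p$-harmonic measure and perturbations of discontinuous boundary data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
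We show that for $1<p\le\infty$, $p\ne2$, the $p$-harmonic measure of a bounded $C^1$ domain in $\R^n$ is universal: every monotone set function on a finite algebra with $m(\emptyset)=0$ and $m(A)+m(A^c)=1$ is a limit of $p$-harmonic measures of boundary partitions. More generally, every monotone, affinely equivariant function of finitely many variables is a limit of solution operators, and the limits can be prescribed independently for different $p$. It follows that the boundary is the union of three Borel sets which are null for all $p\neq2$, three being optimal, and that the $p$-harmonic measures, $1<p\le\infty$, are carried by pairwise disjoint Borel sets. In the opposite direction, for $n<p<\infty$ and any bounded domain, we prove that a countable set of non-isolated boundary points is negligible for all bounded boundary data. This extends a theorem of Kim for continuous data and, for $p>2$, answers a question of Bj\"orn about the disc.
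\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$. For $1<p<\infty$, the continuous weak solutions of
\[ \mathrm{div}(|\nabla u|^{p-2}\nabla u)=0 \]
are called \emph{$p$-harmonic}. For $p=\infty$ we use this name for the viscosity solutions of $\sum u_{x_i}u_{x_j}u_{x_ix_j}=0$. A bounded function $f$ on the boundary of a bounded domain $\Omega\subset\R^n$ has upper and lower Perron solutions $\Hu^pf$ and $\Hl^pf$, and the \emph{$p$-harmonic measure} of $E\subset\bo$ is
\[ \omega_p(x,E)=\Hu^p\chi_E(x). \]
It plays the role of harmonic measure in nonlinear potential theory \cite{HKM} and for the tug-of-war games of \cite{PSSW,PS}.

For every $p$, the set function $\omega_p$ is monotone and satisfies
\begin{equation}\label{eq:dual}
\omega_p(x,E)+\omega_p(x,\bo\setminus E)\ge1 ,
\end{equation}
which just says that $\Hu^p\chi_E\ge\Hl^p\chi_E$. Equality holds when $\chi_E$ is resolutive, for instance when $\Omega$ is smooth and $E$ is open or closed. For $p=2$ there is also additivity, and it has long been asked what replaces it for other $p$. Martio asked whether a union of two null sets is null (see \cite{Kim}), and Baernstein \cite{Ba} compared the measures of different unions of arcs. The general form of such questions is the following.

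\begin{prob}\label{prob:one}
Which relations hold between the $p$-harmonic measures of finitely many sets and of their unions? Which relations hold between $\omega_p$ and $\omega_q$?
\end{prob}

The known results come from Wolff's counterexample to Fatou's theorem in the half-plane \cite{Wo}, extended to $p<2$ by Lewis \cite{Le1}. With it, Llorente, Manfredi and Wu \cite{LMW} showed for each finite $p\ne2$ that the line is a union of finitely many $\omega_p$-null sets. (The account of this theorem in \cite{Kim} speaks of two sets, but \cite{LMW} gives an unspecified finite number; compare \eqref{eq:dual}.) Akman, Lewis and Vogel carried these constructions over to the disc \cite{ALV1}, and Wolff's to complements of planes of low dimension \cite{ALV2}. For trees see \cite{KLW}, and for the decay of the measure of small caps see \cite{LV,Ll}.

Our main result, Theorem \ref{thm:main}, solves Problem \ref{prob:one} up to arbitrarily small errors. \emph{For $p\ne2$ there are no relations other than monotonicity and complementation.} More precisely, let $\Omega$ be a bounded $C^1$ domain, and let $m$ be any monotone function on the subsets of $\{1,\dots,k\}$ with $m(\emptyset)=0$ and $m(A)+m(A^c)=1$. Then $\bo$ has partitions $E_1,\dots,E_k$ for which
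\[ \Big|\omega_p\Big(x,\bigcup_{i\in A}E_i\Big)-m(A)\Big|\le\ep\qquad\text{for all }A, \]
uniformly on any given compact subset of $\Omega$. The theorem in fact prescribes the whole map from $(a_1,\dots,a_k)$ to the solution with data $\sum a_i\chi_{E_i}$. It does so for a compact set of exponents at once, with arbitrary continuous dependence on $p$. The following consequences are exact.
\begin{itemize}
\item[i)] $\bo$ is the union of three Borel sets which are $\omega_p$-null for every $p\ne2$ (Theorem \ref{thm:three}). By \eqref{eq:dual}, two sets never suffice.
\item[ii)] There are pairwise disjoint Borel sets $S_p$, $1<p\le\infty$, such that $\bo\setminus S_p$ is $\omega_p$-null (Theorem \ref{thm:singular}).
\item[iii)] Fatou's theorem fails in $\Omega$ for every $p\ne2$, including $p=\infty$ (Corollary \ref{cor:fatou}).
\end{itemize}

The idea is to study all effective boundary conditions together. Rapidly oscillating stripes carrying the values $a_1,\dots,a_k$ act like a single value $M(a_1,\dots,a_k)$. By using two scales, we see that the closure of the set of these functions $M$ is closed under composition. For $p\ne2$ it contains a nonlinear function. A large deviation estimate turns that function into the median of three numbers, and an interpolation argument from universal algebra, due to Baker and Pixley \cite{BP}, then gives everything else.

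By i), a change of the data on a null set can turn the solution $0$ into the solution $1$. This leads to our second subject.

\begin{prob}\label{prob:two}
On which sets can an arbitrary bounded boundary function be changed without changing its Perron solutions?
\end{prob}

When the unperturbed function is continuous, sets of $p$-capacity zero have this property \cite{BBS}. For $p>n$ only the empty set has capacity zero. In this range Bj\"orn \cite{Bj1} treated countable sets of exterior ray points, and jump discontinuities in the plane. Kim \cite{Kim} used tug-of-war with noise to show that a countable set is negligible for continuous data exactly when it contains no isolated boundary point. For general data Bj\"orn \cite[Section 1]{Bj2} points out that the problem is open for one point on the unit circle, even if the function is continuous elsewhere. Theorem \ref{thm:perturb} shows that Kim's criterion holds for all bounded data, in every bounded domain, when $n<p<\infty$.

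Section 2 collects standard facts. Section 3 introduces periodic patterns, and Section 4 determines the effective conditions they generate. The main results are in Section 5. Section 6, which is independent of Sections 3--5, deals with Problem \ref{prob:two}. Section 7 lists some open problems.

\section{Definitions and preliminary results}

Exponents range over $(1,\infty]$, with the topology given by $1/p$. We write $[k]=\{1,\dots,k\}$ and $|a|=\max|a_i|$ for $a\in\R^k$. A vector $a$ is also regarded as a function on $[k]$. The upper and lower semicontinuous envelopes of a boundary function $f$ are $f^*$ and $f_*$. For a function $u$ in a domain and a boundary point $\xi$ we put $u^*(\xi)=\limsup_{x\to\xi}u(x)$. The distance from $x$ to the complement of the domain is $d(x)$.

As usual, $p$-superharmonic and $p$-subharmonic functions are defined by comparison with $p$-harmonic functions on subdomains.

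\begin{defi}
For bounded $f:\bo\to\R$, the \emph{upper class} of $f$ consists of the $p$-superharmonic functions $u$, bounded below, with $\liminf_{x\to\xi}u(x)\ge f(\xi)$ for all $\xi\in\bo$. Its infimum is $\Hu^pf$, and $\Hl^pf=-\Hu^p(-f)$. If the two agree, $f$ is \emph{resolutive} and we write $H^pf$.
\end{defi}

For the following facts see \cite{HKM,Li} when $p<\infty$ and \cite{ACJ} when $p=\infty$. For varying exponents see also \cite{JLM,BDM}.

\begin{prop}\label{prop:standard}\hfill
\begin{itemize}
\item[i)] If $u$ is $p$-harmonic, so are $\lambda u+\mu$ for $\lambda,\mu\in\R$ and $u\circ R$ for a similarity $R$. The comparison principle and the strong maximum principle hold. Bounded Perron envelopes are $p$-harmonic. A nonnegative $p$-subharmonic function remains so when it is extended by $0$ across a part of the boundary on which it vanishes.
\item[ii)] Let $\Omega$ be bounded, and assume that $\Omega$ is $C^1$ or that $p>n$. If $f$ is continuous, then $H^pf$ exists and takes the boundary values $f$ continuously. Consequently $(\Hu^pf)^*\le f^*$ for bounded $f$, and bounded semicontinuous functions are resolutive.
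\item[iii)] If $p_j\to p$ and the $u_j$ are $p_j$-harmonic and locally uniformly bounded, then a subsequence converges locally uniformly to a $p$-harmonic function.
\item[iv)] A $p$-harmonic function satisfies $|\nabla u|\le C(n,p)\sup|u|/d$. For $p<\infty$ it is $C^1$, it is smooth where $\nabla u\ne0$, and it satisfies Hopf's boundary point lemma in balls.
\end{itemize}
\end{prop}

\begin{lem}\label{lem:barrier}
Let $1<p_0\le p\le\infty$, and let $v$ be $p$-subharmonic in $B(\xi,r)$ with $0\le v\le M$. Suppose that for each $s\le r$ the ball $B(\xi,s)$ contains a closed ball of radius $\theta s$ on which $v=0$. Then
\[ v(x)\le CM(|x-\xi|/r)^\gamma , \]
where $C,\gamma>0$ depend only on $n,p_0,\theta$.
\end{lem}

\begin{proof}
Let $s<r/4$ and let $y$ be the center of the small ball. In the annulus $\theta s<|x-y|<3s$, compare $v$ with a radial $p$-harmonic function. This gives $\sup_{B(\xi,s)}v\le(1-c)\sup_{B(\xi,4s)}v$ with $c=c(n,p_0,\theta)>0$. Now iterate.
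\end{proof}

Until the end of Section 5, $\Omega$ is a bounded $C^1$ domain, and $D$ is either $\Omega$ or a half-space. If $\eta_j\in\partial D$, $\eta_j\to\eta$ and $\lambda_j\to\infty$, then the \emph{blow-ups} $\lambda_j(D-\eta_j)$ converge to the tangent half-space at $\eta$. Applying Lemma \ref{lem:barrier} to functions of the form $(u-b)_+$, extended by zero, gives two facts.
\begin{itemize}
\item[(A)] If $u$ is $p$-subharmonic and bounded above in a half-space, and $u^*\le b$ on its boundary, then $u\le b$. (Let $r\to\infty$.)
\item[(B)] Let $D_j=D$, or let $D_j$ be blow-ups of $D$, and denote the limit by $D_\infty$. Let $p_j\to p$, and let $u_j$ be uniformly bounded $p_j$-harmonic functions in $D_j$ converging to $u$. If $B$ is an open ball and $u_j^*\le b$ on $B\cap\partial D_j$ for large $j$, then $u^*\le b$ on $B\cap\partial D_\infty$.
\end{itemize}
In particular, $H^{p_j}f_j\to H^pf$ locally uniformly if $p_j\to p$ and $f_j\to f$ in $C(\bo)$.

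\begin{lem}\label{lem:remove}
Let $V\subset\partial D$ be relatively open, and let $Z$ be a locally finite union of closed $C^1$ hypersurfaces of $\partial D$ (points, if $n=2$). Let $u$ be bounded and $p$-harmonic in $D$, and let $\varphi$ be upper semicontinuous. If $u^*\le\varphi$ on $V\setminus Z$, then $u^*\le\varphi$ on $V$.
\end{lem}

\begin{proof}
Suppose that $L=u^*(\xi)>b>\varphi(\xi)$ for some $\xi\in V$. Take $x_j\to\xi$ with $u(x_j)\to L$. Blow up by the factor $1/d(x_j)$ about a boundary point nearest to $x_j$. A subsequence converges to a $p$-harmonic function $v\le L$ in a half-space which attains the value $L$. Hence $v\equiv L$. Along a further subsequence, the blow-ups of $Z$ accumulate only on finitely many hyperplanes of the boundary of the half-space. Away from these, $v^*\le b$ by (B). This is a contradiction.
\end{proof}

\section{Periodic patterns and their means}

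\begin{defi}
A \emph{mean} is a function $F:\R^k\to\R$ which is nondecreasing in each variable and satisfies
\[ F(\lambda a_1+\mu,\dots,\lambda a_k+\mu)=\lambda F(a)+\mu\qquad\text{for all }\lambda,\mu\in\R. \]
A \emph{pattern} is a $1$-periodic, right-continuous step function $c:\R\to[k]$.
\end{defi}

Means are odd and satisfy $|F(a)-F(b)|\le|a-b|$. Compositions of means are means. Every mean of two variables is linear. The median $\med(a_1,a_2,a_3)$ is a nonlinear mean.

Let $g$ be a bounded upper semicontinuous function on $\R$. In the half-space $\R^n_+=\{x_n>0\}$, let $U_{p,g}$ be the supremum of all bounded $p$-subharmonic functions $v$ with $v^*(x)\le g(x_1)$ on the boundary. By (A) it is bounded, and it is $p$-harmonic since it is a Perron envelope. Lemma \ref{lem:barrier} applies uniformly to all these $v$, so $U_{p,g}^*\le g$. Radial barriers in the exterior of tangent balls show that the lower limits of $U_{p,g}$ at the boundary are at least $g_*$.

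The function $U_{p,g}$ inherits the symmetries of the data. In particular, it depends only on $(x_1,x_n)$, and it is periodic in $x_1$ if $g$ is. In the periodic case it converges uniformly, as $x_n\to\infty$, to a constant $T_p(g)$. Indeed, its maximum and minimum on $\{x_n=t\}$ are monotone in $t$ by (A). A limit of vertical translates is then an entire $p$-harmonic function which attains its supremum, and so is constant.

We record one consequence. Let $g_j,g$ be $1$-periodic and uniformly bounded, and let $p_j\to p$. Then
\begin{equation}\label{eq:usc}
U_{p_j,g_j}\to u\ \text{ and }\ u^*\le g\quad\Longrightarrow\quad\limsup_j T_{p_j}(g_j)\le T_p(g).
\end{equation}
To see this, note that $T_{p_j}(g_j)\le\max_{x_n=t}U_{p_j,g_j}$ and $u\le U_{p,g}$. Let first $j$ and then $t$ tend to infinity.

For a pattern $c$ we now define
\[ M_c(p,a)=T_p\big((a\circ c)^*\big). \]
For finite $p$, the ingredients of the next lemma are close to those in \cite{Wo,Bj1}.

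\begin{lem}\label{lem:mean}
$M_c$ is continuous, and $M_c(p,\cdot)$ is a mean for each $p$.
\end{lem}

\begin{proof}
Of the properties of a mean, only oddness is not immediate. Put $g=a\circ c$, $U=U_{p,g^*}$ and $V=-U_{p,(-g)^*}$. We have to prove that $U=V$.

Consider first data $g_0$ which are constant on each side of the origin. Then $U_{p,g_0^*}$ is invariant under dilations. So it is a function $f(\vartheta)$ of the polar angle in the $(x_1,x_n)$-plane. The equation becomes $(|f'|^{p-2}f')'=0$, or $(f')^2f''=0$ in the viscosity sense if $p=\infty$. Thus $f$ is the affine function with the given end values. The same applies to $-g_0$. Hence this is the only bounded $p$-harmonic function whose boundary limits lie between $(g_0)_*$ and $g_0^*$.

It follows from (B) that the blow-ups of $U$ and $V$ at a jump of $g$ have the same limit. By Lemma \ref{lem:barrier} the convergence is uniform on the whole unit semicircle. So $U-V\to0$ at the jumps. Since $U$ and $V$ both take the values $g$ elsewhere, periodicity gives
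\begin{equation}\label{eq:UV}
\sup_{x_n=h}|U-V|\to0\qquad\text{as }h\to0 .
\end{equation}

Let $p<\infty$ and $\ep>0$. Test both equations over one period with $(U-V-\ep)_+$, multiplied by a cutoff function that falls from $1$ to $0$ between the heights $t$ and $t+1$. The term containing the derivative of the cutoff tends to $0$ as $t\to\infty$, since $|\nabla U|+|\nabla V|\le C/x_n$. Strict monotonicity of $\zeta\mapsto|\zeta|^{p-2}\zeta$ gives $\nabla(U-V-\ep)_+=0$. Hence $U\le V+\ep$, and in the same way $V\le U+\ep$.

For $p=\infty$ we use the theorem of \cite{PSSW} that a bounded Lipschitz function on a subset of a length space has a unique absolutely minimal Lipschitz extension, namely the continuum value of tug-of-war. This value is monotone in the data and commutes with adding constants. In $\{x_n\ge h\}$ both $U$ and $V$ are absolutely minimal, because for bounded functions comparison with cones extends to unbounded open sets. Therefore $\sup_{x_n\ge h}|U-V|=\sup_{x_n=h}|U-V|$, and \eqref{eq:UV} gives $U=V$.

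Finally, (B) and \eqref{eq:usc} show that $M_c(\cdot,a)$ is upper semicontinuous. By oddness it is continuous. Joint continuity follows because means are $1$-Lipschitz.
\end{proof}

Let $\tau_\delta(p)=T_p(\chi_{[0,\delta]+\Z})$ for $0<\delta<1$. The pattern with two intervals of lengths $\delta$ and $1-\delta$ then has the mean $\tau_\delta a_1+(1-\tau_\delta)a_2$.

To estimate $\tau_\delta$ we use the singular solutions of Krol' and Aronsson; see \cite{Ar} and \cite[Section 3]{ALV1}. For $1<p<\infty$ there is a positive $p$-harmonic function $h=r^{-\alpha(p)}\phi(\vartheta)$ in the upper half-plane which vanishes continuously on $\R\setminus\{0\}$, with $\max\phi=1$ and
\[ \alpha(p)=\frac{3-p+2\sqrt{p^2-3p+3}}{3(p-1)} . \]
Letting $p\to\infty$ and using Proposition \ref{prop:standard} and Lemma \ref{lem:barrier}, we obtain such a function for $p=\infty$, with $\alpha(\infty)=1/3$. The function $\alpha$ is strictly decreasing, and $\alpha(2)=1$. The lower bound in the next lemma is the one used in \cite{ALV1} to reprove Wolff's key lemma for $p>2$.

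\begin{lem}\label{lem:exponent}
For each $p$ there is $C$ such that
\[ C^{-1}\delta^{\alpha(p)}\le\tau_\delta(p)\le C\delta^{\alpha(p)}\qquad\text{for all small }\delta . \]
\end{lem}

\begin{proof}
We work in the plane of $z=x_1+ix_n$. Let $U$ be the solution defining $\tau_\delta(p)$, and put $\alpha=\alpha(p)$.

By Lemma \ref{lem:barrier}, $U\ge1/2$ in a half-disc of radius $c\delta$ about $\delta/2$. Comparison outside this half-disc gives $U(z)\ge c'\delta^\alpha h(z-\delta/2)$. By periodicity, $U\ge c''\delta^\alpha$ at height $1$. The lower bound follows from (A).

Let $m$ be the maximum of $U$ on the semicircle $|z|=1/4$. As in (A), $U\le m$ outside the discs of radius $1/4$ about the integers. In particular $\tau_\delta(p)\le m$. In the half-disc about $0$, comparison gives $U(z)\le m+C\delta^\alpha h(z+i\delta)$. Hence, everywhere,
\[ U(z)\le m+C\big(\delta/\dist(z,\Z)\big)^\alpha . \]
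Suppose that $m/\delta^\alpha\to\infty$ along a sequence $\delta\to0$. Then a subsequence of $U/m$ converges to a $p$-harmonic function $u\le1$. By Lemma \ref{lem:barrier}, $u$ vanishes on $\R\setminus\Z$, and the maximum points on the semicircle stay away from $\R$. So $u=1$ at an interior point, contrary to the strong maximum principle.
\end{proof}

The next lemma identifies $T_p(g)$ as an effective boundary value. Its proof follows the usual scheme of boundary homogenization; compare \cite{Fe,FK}. Stripes are convenient here, because their trace on any transversal hyperplane consists of the same stripes, up to a similarity.

\begin{lem}\label{lem:homog}
Let $g$ be bounded, upper semicontinuous and $1$-periodic. Let $\xi\in\partial D$, and let $e$ be a vector which is not normal to $\partial D$ at $\xi$. Let $p_j\to p$ and $\lambda_j\to\infty$, and let $u_j$ be uniformly bounded $p_j$-harmonic functions in $D$ converging to $u$. If
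\[ u_j^*(\eta)\le g(\lambda_j\,e\cdot\eta) \]
in a fixed neighborhood of $\xi$ in $\partial D$, then $u^*(\xi)\le T_p(g)$.
\end{lem}

\begin{proof}
Choose $r,\kappa>0$ so that on $B(\xi,2r)\cap\partial D$ the hypothesis holds and the tangential part $e'$ of $e$ satisfies $|e'|\ge\kappa$. Given $\ep>0$, choose $t$ with $U_{p,g}\le T_p(g)+\ep$ on $\{x_n\ge\kappa t\}$. Put $b=T_p(g)+2\ep$. We claim that, for large $j$,
\begin{equation}\label{eq:layer}
u_j(x)\le b\qquad\text{if }x\in B(\xi,r)\text{ and }d(x)=t/\lambda_j .
\end{equation}

If not, take points $x_j$ violating \eqref{eq:layer} and nearest boundary points $\eta_j$. Along a subsequence, $\eta_j\to\eta$ and $\lambda_je\cdot\eta_j\to s$ modulo $1$, and the functions $u_j(\eta_j+y/\lambda_j)$ converge to a $p$-harmonic function $v$ in the tangent half-space at $\eta$. By (B), $v^*(y)\le g(s+e'\cdot y)$ on the boundary. After a similarity of ratio $|e'|$, the function $v$ is one of those in the definition of $U_{p,g}$. Hence $v\le T_p(g)+\ep$ at distance $t$ from the boundary. But $v\ge b$ at the limit of $\lambda_j(x_j-\eta_j)$. This proves \eqref{eq:layer}.

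Consider the function in $B(\xi,r)$ which equals $(u_j-b)_+$ where $d>t/\lambda_j$, and $0$ elsewhere. It is $p_j$-subharmonic and vanishes outside $D$. Lemma \ref{lem:barrier} gives $u(x)\le b+C|x-\xi|^\gamma$ in the limit. So $u^*(\xi)\le b$, and $\ep$ was arbitrary.
\end{proof}

\section{Characterization of the means generated by patterns}

Let $P\subset(1,\infty]$ be compact. Denote by $\CC_k(P)$ the set of functions on $P\times\R^k$ which are locally uniform limits of functions $M_c$ with $c:\R\to[k]$. They are continuous, and they are means for each $p$. Constant patterns give the coordinate projections.

\begin{lem}\label{lem:compose}
If $F\in\CC_l(P)$ and $G_1,\dots,G_l\in\CC_k(P)$, then the function $F(p,G_1(p,a),\dots,G_l(p,a))$ belongs to $\CC_k(P)$.
\end{lem}

\begin{proof}
Since means are $1$-Lipschitz, we may assume that $F=M_c$ and $G_i=M_{c_i}$. For positive integers $j$, define patterns
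\[ c^j(s)=c_{c(s)}(js). \]
Fix $a$, let $p_j\to p$ in $P$, and put $b_i=G_i(p,a)$. Let $u$ be a subsequential limit of $U_{p_j,(a\circ c^j)^*}$. Lemma \ref{lem:homog} gives $u^*\le(b\circ c)^*$ away from the jumps of $c$, and Lemma \ref{lem:remove} gives it at the jumps. By \eqref{eq:usc},
\[ \limsup_j M_{c^j}(p_j,a)\le M_c(p,b). \]
The same inequality for $-a$ shows that $M_{c^j}(p_j,a)\to M_c(p,b)$. This holds along every subsequence of indices. Compactness of $P$ and the Lipschitz bound therefore give locally uniform convergence.
\end{proof}

\begin{lem}\label{lem:linear}
If $\lambda_1,\dots,\lambda_k\ge0$ are continuous on $P$ and have sum $1$, then $\sum\lambda_i(p)a_i$ belongs to $\CC_k(P)$.
\end{lem}

\begin{proof}
Let $\Lambda$ be the set of $\lambda\in C(P,[0,1])$ with $\lambda a_1+(1-\lambda)a_2\in\CC_2(P)$. It is closed, and by Lemma \ref{lem:compose}
\begin{equation}\label{eq:mix}
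\lambda,\mu,\nu\in\Lambda\quad\Longrightarrow\quad\lambda\mu+(1-\lambda)\nu\in\Lambda .
\end{equation}
It contains $0$, $1$ and all the $\tau_\delta$. Translation by $1/2$ shows that $\tau_{1/2}=1-\tau_{1/2}$. So $\Lambda$ contains $1/2$, and hence all constants in $[0,1]$.

Let $\psi:[0,1]^l\to[0,1]$ be continuous. Its Bernstein polynomials, evaluated at $(\tau_{\delta_1},\dots,\tau_{\delta_l})$, arise from constants by repeated use of \eqref{eq:mix}. Thus $\psi(\tau_{\delta_1},\dots,\tau_{\delta_l})\in\Lambda$. The $\tau_\delta$ separate the points of $P$, by Lemma \ref{lem:exponent} and the strict monotonicity of $\alpha$. The Stone--Weierstrass theorem, followed by truncation, now gives $\Lambda=C(P,[0,1])$.

If all $\lambda_i>0$, then $\sum\lambda_ia_i$ is a composition of such means of two variables. The general case follows by approximation.
\end{proof}

\begin{lem}\label{lem:median}
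If $p\ne2$, then $\med\in\CC_3(\{p\})$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:exponent}, $\tau_{1/l}(p)\ne1/l$ for some $l$. Let $F$ be the mean of the pattern with $l$ equal intervals. Then $F(\chi_{\{i\}})=\tau_{1/l}(p)$ for each $i$, so $A\mapsto F(\chi_A)$ is not additive. Since $F(\chi_A)+F(\chi_{A^c})=1$, there is a partition $A_1,A_2,A_3$ of $[l]$ with $\sum F(\chi_{A_i})\ne1$. Identify the variables within each $A_i$, and average over the permutations of the three new variables. By Lemmas \ref{lem:compose} and \ref{lem:linear}, this gives a symmetric $G\in\CC_3(\{p\})$ with
\[ \theta:=G(1,0,0)\ne\tfrac13 . \]

Let $G_N$ be the $N$-fold iterate of $G$. Its variables $b_w$ are indexed by the words $w\in[3]^N$, and it is defined by $G_1=G$ and
\[ G_{N+1}(b)=G\big(G_N((b_{1w})_w),\,G_N((b_{2w})_w),\,G_N((b_{3w})_w)\big). \]
Let $n_i(w)$ be the number of occurrences of $i$ in $w$. We have $G(t,1,1)=1+(t-1)\theta$, so homogeneity and induction give
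\[ G_N\big((t^{n_i(w)})_w\big)=\big(1+(t-1)\theta\big)^N\qquad(t>0). \]

If $\theta<1/3$, let $\kappa(w)$ be an index $i$ for which $n_i(w)$ is largest, and take $t$ slightly larger than $1$. If $\theta>1/3$, let $\kappa(w)$ be an index for which $n_i(w)$ is smallest, and take $t$ slightly smaller than $1$. In both cases
\[ \rho:=t^{-1/3}\big(1+(t-1)\theta\big)<1,\qquad t^{\,n_i(w)-N/3}\ge1\ \text{ if }\kappa(w)=i . \]
The mean $K_N(a)=G_N((a_{\kappa(w)})_w)$ belongs to $\CC_3(\{p\})$. By monotonicity, $K_N(\chi_{\{i\}})\le\rho^N$ for $i=1,2,3$.

If $a_i$ is a largest coordinate of $a$, then $a\le\med(a)+2|a|\chi_{\{i\}}$. Hence $K_N(a)\le\med(a)+2|a|\rho^N$. Oddness gives the matching lower bound, so $K_N\to\med$.
\end{proof}

\begin{thm}\label{thm:patterns}
Let $F:P\times\R^k\to\R$ be continuous. Suppose that each $F(p,\cdot)$ is a mean, and that $F(2,\cdot)$ is linear if $2\in P$. Then $F\in\CC_k(P)$.
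\end{thm}

\begin{proof}
First let $P=\{p\}$. If $p=2$, apply Lemma \ref{lem:linear}. If $p\ne2$, we show that on any finite subset of $\R^k$ the mean $F$ agrees with an element of $\CC_k(\{p\})$.

Consider two vectors $a,b$. Given $s,t\in\R$, put $\mu=\max_i(sa_i+tb_i)$. Then $sa\le-tb+\mu$, and so
\[ sF(a)+tF(b)\le\max_i\,(sa_i+tb_i). \]
Thus $(F(a),F(b))$ lies in the convex hull of the points $(a_i,b_i)$. In other words, some linear mean agrees with $F$ at $a$ and $b$. It belongs to $\CC_k(\{p\})$ by Lemma \ref{lem:linear}.

For vectors $a^1,\dots,a^N$ with $N\ge3$ we use the induction of \cite{BP}. For $i=1,2,3$, let $G_i\in\CC_k(\{p\})$ agree with $F$ at all these vectors except possibly $a^i$. At each vector at least two of the $G_i$ have the right value. So $\med(G_1,G_2,G_3)$ agrees with $F$ at all of them, and it belongs to $\CC_k(\{p\})$ by Lemmas \ref{lem:compose} and \ref{lem:median}. Interpolating on finer and finer nets in $\{|a|\le1\}$, we get $F\in\CC_k(\{p\})$.

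Now let $P$ be general and let $\ep>0$. For each $q\in P$ we have found a pattern $c_q$ such that $\max_{|a|\le1}|M_{c_q}(p,a)-F(p,a)|<\ep$ for $p=q$. By continuity this also holds for $p$ near $q$. Choose a finite partition of unity $(\lambda_q)$ subordinate to these neighborhoods. Then $\sum_q\lambda_q(p)M_{c_q}(p,a)$ is within $\ep$ of $F$ for $|a|\le1$. It belongs to $\CC_k(P)$ by Lemmas \ref{lem:compose} and \ref{lem:linear}.
\end{proof}

\section{Main results for $p$-harmonic measures}

Let $P\subset(1,\infty]$ be compact. We call $F:P\times\bo\times\R^k\to\R$ \emph{admissible} if it is continuous, each $F(p,\xi,\cdot)$ is a mean, and this mean is linear when $p=2$. A \emph{coloring} is a Borel map $c:\bo\to[k]$. It is the same thing as a Borel partition $E_i=c^{-1}(i)$, and $a\circ c=\sum a_i\chi_{E_i}$.

\begin{lem}\label{lem:local}
Let $F$ be admissible and let $\ep>0$. There are colorings $c_j$ with the following property, which also holds along subsequences. Let $V\subset\bo$ be relatively open, $|a|\le1$, and $p_j\to p$ in $P$. Let $u_j$ be uniformly bounded $p_j$-harmonic functions in $\Omega$ converging to $u$, with $u_j^*\le(a\circ c_j)^*$ on $V$. Then $u^*\le F(p,\cdot,a)+\ep$ on $V$.
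\end{lem}

\begin{proof}
Cover $\bo$ by finitely many open balls $B_l$ with centers $\xi_l\in\bo$. Let $e_l$ be a unit tangent vector at $\xi_l$. Take the balls so small that $\partial B_l$ meets $\bo$ transversally, that $e_l$ is nowhere normal to $\bo$ in $\overline B_l$, and that
\[ |F(p,\xi,a)-F(p,\xi_l,a)|\le\ep/2\qquad(p\in P,\ \xi\in B_l\cap\bo,\ |a|\le1). \]
Theorem \ref{thm:patterns} gives patterns $c^l$ with $|M_{c^l}(p,a)-F(p,\xi_l,a)|\le\ep/2$ for the same $p$ and $a$. Define
\[ c_j(\xi)=c^l(j\,e_l\cdot\xi), \]
where $l$ is the first index with $\xi\in B_l$. This index is locally constant outside $Z=\bo\cap\bigcup\partial B_l$. So Lemma \ref{lem:homog} gives the conclusion on $V\setminus Z$, and Lemma \ref{lem:remove} extends it to $V$.
\end{proof}

\begin{thm}[Universality]\label{thm:main}
Let $\Omega\subset\R^n$ be a bounded $C^1$ domain, let $P\subset(1,\infty]$ be compact, and let $F$ be admissible. For every compact $K\subset\Omega$ and every $\ep>0$ there is a coloring $c$ such that
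\[ H^pF(p,\cdot,a)-\ep\le\Hl^p(a\circ c)_*\le\Hu^p(a\circ c)^*\le H^pF(p,\cdot,a)+\ep\quad\text{on }K \]
for all $p\in P$ and $|a|\le1$. In particular, if $F$ does not depend on $\xi$, then both Perron solutions of $\sum a_i\chi_{E_i}$ are within $\ep$ of $F(p,a)$ on $K$.
\end{thm}

\begin{proof}
Take $c_j$ from Lemma \ref{lem:local} with $\ep/2$ in place of $\ep$. We show that $c=c_j$ works for large $j$. By oddness it is enough to prove the last inequality.

Suppose that it fails for infinitely many $j$, with parameters $p_j$, $a^j$ and at points $x_j\in K$. We may assume that $p_j\to p$, $a^j\to a$ and $x_j\to x$, and that $u_j=\Hu^{p_j}(a\circ c_j)^*$ converges to some $u$. Replacing $a^j$ by $a$ changes both sides of the inequality by at most $|a^j-a|$. Hence
\[ u(x)\ge H^pF(p,\cdot,a)(x)+\ep . \]
On the other hand, Lemma \ref{lem:local} and the comparison principle give $u\le H^pF(p,\cdot,a)+\ep/2$. This is a contradiction.
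\end{proof}

The sets $E_i$ constructed here are elementary: their relative boundaries lie in finitely many spheres and hyperplanes. In a ball the theorem describes all possible limits of solution operators.

\begin{cor}\label{cor:ball}
Let $\Omega$ be the unit ball, let $p\ne2$, and let $(u_a)_{a\in\R^k}$ be functions in $\Omega$. The following conditions are equivalent.
\begin{itemize}
\item[i)] There are colorings $c_j$ such that, for every $a$, both Perron solutions of $a\circ c_j$ converge locally uniformly to $u_a$.
\item[ii)] Each $u_a$ is $p$-harmonic, and $a\mapsto u_a(x)$ is a mean for each $x$.
\end{itemize}
\end{cor}

\begin{proof}
The implication i) $\Rightarrow$ ii) follows from the definitions and Proposition \ref{prop:standard}. For the converse, apply Theorem \ref{thm:main} to $F(p,\xi,a)=u_a(r\xi)$. Its $p$-harmonic extension is $u_a(rx)$. Then let $r\uparrow1$.
\end{proof}

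Call a function $m$ on the subsets of $[k]$ \emph{self-dual} if it is monotone, $m(\emptyset)=0$, and $m(A)+m([k]\setminus A)=1$ for all $A$. Its Choquet integral is
\[ F_m(a)=-b+\int_{-b}^{b}m(\{i:a_i>t\})\,dt\qquad(b\ge|a|). \]
This does not depend on $b$, and it is a mean; oddness follows from the complementation rule. Since $F_m(\chi_A)=m(A)$, Theorem \ref{thm:main} contains the following statement.

\begin{cor}\label{cor:sets}
Let $m_p$, $p\in P$, be self-dual functions which depend continuously on $p$, with $m_2$ additive if $2\in P$. For every compact $K\subset\Omega$ and $\ep>0$ there is a Borel partition $E_1,\dots,E_k$ of $\bo$ such that
\[ \Big|\omega_p\Big(x,\bigcup_{i\in A}E_i\Big)-m_p(A)\Big|\le\ep\qquad(x\in K,\ p\in P,\ A\subset[k]). \]
\end{cor}

Exact statements require a substitute for the Borel--Cantelli lemma, since subadditivity is not available. As in \cite{LMW}, we build the majorants one scale at a time.

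\begin{lem}\label{lem:BC}
For $j\ge1$, let $F_j(p,a)$ be admissible and independent of $\xi$, with $p\in P_j$ and $a\in\R^{k_j}$. There are colorings $c_j:\bo\to[k_j]$ with the following property. If $p$ and sets $A_j\subset[k_j]$ satisfy $p\in P_j$ and $F_j(p,\chi_{A_j})=0$ for all large $j$, then
\[ \{\xi:\ c_j(\xi)\in A_j\text{ for infinitely many }j\} \]
is $\omega_p$-null.
\end{lem}

\begin{proof}
Fix $x_0\in\Omega$. By induction on $j$ we construct $c_j$ and, for each $A\subset[k_j]$, a continuous $\varphi_{j,A}:\bo\to[0,1]$ which equals $1$ on $c_j^{-1}(A)$. Let $\mathcal F_j$ be the finite family consisting of $0$ and all maxima of functions $\varphi_{l,A}$ with $l<j$. Let
\[ Q_A=\{p\in P_j:F_j(p,\chi_A)=0\}, \]
which is compact. We require that
\begin{equation}\label{eq:step}
H^p\max(f,\varphi_{j,A})(x_0)<H^pf(x_0)+2^{-j}\qquad(f\in\mathcal F_j,\ p\in Q_A).
\end{equation}

Apply Lemma \ref{lem:local} to $F_j$ with $\ep=2^{-j-1}$, and call the resulting colorings $\tilde c_i$. Fix $f$ and $A$, and let $C_i$ be the closure of $\tilde c_i^{\,-1}(A)$. Suppose that $p_i\to p$ in $Q_A$ and that $\Hu^{p_i}\max(f,\chi_{C_i})\to u$ along a subsequence. If $f(\xi)<b<1$, then in a fixed neighborhood of $\xi$
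\[ \max(f,\chi_{C_i})\le(a\circ\tilde c_i)^*,\qquad a=b+(1-b)\chi_A . \]
Since $F_j(p,a)=b$, we get $u^*(\xi)\le b+\ep$. Also $u\le1$. Hence $u^*\le f+\ep$ on $\bo$, and $u\le H^pf+\ep$. By compactness of $Q_A$, for all large $i$,
\[ \Hu^p\max(f,\chi_{C_i})(x_0)<H^pf(x_0)+2^{-j}\qquad(p\in Q_A). \]
Fix one $i$ which works for all $f$ and $A$, and put $c_j=\tilde c_i$.

Next let $\varphi^L=(1-L\dist(\cdot,C_i))_+$. If $L\to\infty$ and $p_L\to p$ in $Q_A$, then by (B) every limit $v$ of $H^{p_L}\max(f,\varphi^L)$ satisfies $v^*\le\max(f,\chi_{C_i})$. Hence $v\le\Hu^p\max(f,\chi_{C_i})$. By compactness again, $\varphi_{j,A}=\varphi^L$ satisfies \eqref{eq:step} for large $L$. This completes the induction.

Now let $p$ and $A_j$ be as in the statement, and let $J$ be large. As $N\to\infty$, the functions $H^p\max_{J\le j\le N}\varphi_{j,A_j}$ increase to a $p$-harmonic function $u\ge0$. By \eqref{eq:step}, $u(x_0)\le2^{1-J}$. Moreover, $u$ has the limit $1$ at every point of $\bigcup_{j\ge J}c_j^{-1}(A_j)$. So the set in the statement has measure $0$ at $x_0$, and hence everywhere by the strong maximum principle.
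\end{proof}

\begin{thm}\label{thm:three}
Let $m$ be self-dual with values in $\{0,1\}$. There is a Borel partition $E_1,\dots,E_k$ of $\bo$ such that
\[ \omega_p\Big(\cdot\,,\bigcup_{i\in A}E_i\Big)\equiv m(A)\qquad\text{for all }A\subset[k]\text{ and all }p\in(1,\infty]\setminus\{2\}. \]
In particular, $\bo$ is the union of three Borel sets which are $\omega_p$-null for every $p\ne2$. It is never the union of two $\omega_p$-null sets.
\end{thm}

\begin{proof}
Apply Lemma \ref{lem:BC} with $F_j=F_m$ and with compact sets $P_j$ increasing to $(1,\infty]\setminus\{2\}$. Put $\xi$ in $E_i$ if $i$ is the least number which occurs infinitely often in the sequence $c_j(\xi)$. If $m(A)=0$, the lemma with $A_j=A$ shows that $\bigcup_{i\in A}E_i$ is null. If $m(A)=1$, apply this to the complement and use \eqref{eq:dual}.

For the three null sets take $k=3$, with $m(A)=1$ exactly when $A$ has at least two elements. The last assertion follows from \eqref{eq:dual}.
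\end{proof}

\begin{thm}\label{thm:singular}
There is a Borel function $\sigma:\bo\to[0,1]$ such that, for every $p\in(1,\infty]$, the complement of $S_p=\{\sigma=1/p\}$ is $\omega_p$-null. Thus $\omega_p(\cdot,S_p)\equiv1$, while $\omega_q(\cdot,S_p)\equiv0$ for $q\ne p$. For every bounded function $\psi$ on $[0,1]$, the function $\psi\circ\sigma$ is resolutive for all $p$, and
\[ H^p(\psi\circ\sigma)\equiv\psi(1/p). \]
\end{thm}

\begin{proof}
Use the colors $0,\dots,j$ and $P_j=[1+1/j,\infty]$. Let
\[ F_j(p,a)=\sum_{i=0}^j\big(1-|i-j/p|\big)_+\,a_i . \]
This is a linear mean for each $p$. It vanishes at the indicator of $A_j=\{i:|i-j/p|\ge1\}$. By Lemma \ref{lem:BC}, $c_j/j\to1/p$ outside an $\omega_p$-null set. So we can take $\sigma=\limsup_jc_j/j$. The values of $\omega_q(\cdot,S_p)$ follow from monotonicity and \eqref{eq:dual}. The last assertion follows from $|\psi\circ\sigma-\psi(1/p)|\le2\sup|\psi|\,\chi_{\bo\setminus S_p}$.
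\end{proof}

Wolff's theorem also follows, in every bounded $C^1$ domain and for $p=\infty$ as well. Let $\nu$ be the inner unit normal.

\begin{cor}\label{cor:fatou}
Let $p\in(1,\infty]\setminus\{2\}$. There is a $p$-harmonic function $u$ in $\Omega$ with $0\le u\le1$ such that, for almost every $\xi\in\bo$,
\[ \liminf_{t\downarrow0}u(\xi+t\nu(\xi))=0,\qquad\limsup_{t\downarrow0}u(\xi+t\nu(\xi))=1 . \]
\end{cor}

\begin{proof}
Fix $x_0\in\Omega$, and let $b_j$ be $0$ for even $j$ and $1$ for odd $j$. We construct continuous $f_j:\bo\to[0,1]$, starting from $f_1=0$, and we put $u_j=H^pf_j$.

Given $f_j$, choose $t_j<2^{-j}$ so small that the points $\xi+t_j\nu(\xi)$ lie in $\Omega$ and $|u_j(\xi+t_j\nu(\xi))-f_j(\xi)|\le2^{-j}$ for all $\xi$. Let $K_j\subset\Omega$ be a compact set containing these points, $x_0$, $\{d\ge1/j\}$ and the earlier sets $K_l$. Apply Theorem \ref{thm:main} with $P=\{2,p\}$ and
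\[ F(p,\xi,a)=f_j(\xi)a_1+(1-f_j(\xi))a_2,\qquad F(2,\xi,a)=b_ja_1+(1-b_j)a_2 . \]
For both exponents, the solutions with data $(1-L\dist(\cdot,E_1))_+$ decrease locally uniformly to the Perron solution of $\chi_{\overline E_1}$ as $L\to\infty$. Taking $\ep$ small and $L$ large, we obtain a continuous $f_{j+1}$ with
\[ |u_{j+1}-u_j|\le2^{-j}\ \text{ on }K_j,\qquad\int|f_{j+1}-b_j|\,d\omega_2(x_0,\cdot)\le2^{-j}. \]

The limit $u=\lim u_j$ satisfies $|u(\xi+t_j\nu(\xi))-f_j(\xi)|\le3\cdot2^{-j}$. Also $f_{j+1}-b_j\to0$ almost everywhere for harmonic measure. Harmonic measure and surface measure have the same null sets \cite{Da}, so the result follows.
\end{proof}

\section{Perturbations of arbitrary boundary data}

In this section $n<p<\infty$, $\Omega$ is an arbitrary bounded domain, and we omit the superscript $p$. The first lemma bounds the difference of two solutions, with no dependence on the moduli of continuity of their data. It uses Hardy's inequality
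\[ \int_\Omega|\varphi/d|^p\le C(n,p)\int_\Omega|\nabla\varphi|^p,\qquad\varphi\in W_0^{1,p}(\Omega), \]
which holds in every such domain because $p>n$; see \cite{Le2}.

\begin{lem}\label{lem:diff}
Let $u,v\in C(\overline\Omega)$ be $p$-harmonic with $|u|,|v|\le1$. Let $\xi\in\bo$, and suppose that $u\le v$ on $\bo\cap B(\xi,r)$. Then
\[ u(x)-v(x)\le C(n,p)\Big(\frac{|x-\xi|}{r}\Big)^\beta\quad\text{in }\Omega,\qquad\beta=\frac{p-n}{p(p-1)} . \]
\end{lem}

\begin{proof}
We may take $r=1$. Let $\eta$ be a standard cutoff function, compactly supported in $B(\xi,1)$ and equal to $1$ on $B(\xi,1/2)$. For $t>0$ put $w=(u-v-t)_+$ and $z=w^{p-1}$. Then $\eta z$ is Lipschitz with compact support in $\Omega$.

Test both equations with $\eta^pz^{p-1}=\eta^pw^{(p-1)^2}$ and subtract. Since $p>2$,
\[ (|\nabla u|^{p-2}\nabla u-|\nabla v|^{p-2}\nabla v)\cdot\nabla w\ge c|\nabla w|^p . \]
Moreover, $w^{(p-1)^2-1}|\nabla w|^p$ is a constant multiple of $|\nabla z|^p$, and $|\nabla u|+|\nabla v|\le C/d$. Therefore
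\[ \int\eta^p|\nabla z|^p\le C\int\Big(\frac{\eta z}{d}\Big)^{p-1}|\nabla\eta| . \]
Put $I=\int|\nabla(\eta z)|^p<\infty$. The inequalities of H\"older and Hardy give $I\le C+CI^{(p-1)/p}$, so $I\le C$. Extend $\eta z$ by zero. It vanishes at $\xi$, so Morrey's inequality gives $z(x)\le C|x-\xi|^{1-n/p}$ in $B(\xi,1/2)$. Let $t\to0$. Outside this ball the assertion is trivial.
\end{proof}

The strong comparison principle is not known for $n\ge3$. In the next proof we avoid it by taking extrema over balls of variable radius, a device introduced by Caffarelli \cite{Ca} for free boundary problems.

\begin{lem}\label{lem:PL}
Let $0$ be a non-isolated point of $\bo$. Let $u,v$ be bounded and $p$-harmonic in $\Omega$, with $u(x)-v(x)\le C_0(d(x)/|x|)^\beta$. Then $u\le v$.
\end{lem}

\begin{proof}
Suppose that $M=\sup(u-v)>0$. Choose $s>0$ with $C_0(2s)^\beta\le M/4$. By the gradient estimate there is $\delta\in(0,s/2)$ such that $u$ and $v$ oscillate by at most $M/8$ on $B_x=\overline B(x,\delta|x|)$ whenever $x\in\Omega$ and $d(x)\ge s|x|$. For these $x$ put
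\[ W(x)=\max_{B_x}u-\min_{B_x}v . \]
Then $W$ is continuous, $L:=\sup W\ge M$, and
\begin{equation}\label{eq:edge}
W(x)\le M/2\qquad\text{if }s|x|\le d(x)\le2s|x| .
\end{equation}

\emph{Claim. If $W$ has an interior local maximum at $x$, then $W$ is constant near $x$.}

Let $y,z\in B_x$ be a maximum point of $u$ and a minimum point of $v$. If $u$ is constant on $B_x$, take $y=x$. Otherwise $y\in\partial B_x$, and $\nabla u(y)\ne0$ by Hopf's lemma. Treat $v$ and $z$ in the same way.

Identify a two-dimensional subspace containing $x$ and $y$ with $\mathbb C$, so that $y=\zeta x$ with $|\zeta-1|\le\delta$. Let $R$ be multiplication by $\zeta$ on this plane and by $|\zeta|$ on its orthogonal complement. Then $R$ is a similarity with $Rx=y$ and $\|R-\mathrm{Id}\|\le\delta$. Choose $S$ in the same way with $Sx=z$. Thus
\[ u\circ R-v\circ S\le W,\qquad\text{with equality at }x . \]
The left side has a local maximum at $x$, so the $p$-harmonic functions $u\circ R$ and $v\circ S$ have the same gradient there. If this gradient is zero, both functions are constant near $x$, by the choice of $y$ and $z$. If it is not, their difference solves a linear uniformly elliptic equation near $x$, and is constant by the strong maximum principle. In either case $W\ge W(x)$ near $x$, which proves the claim.

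Take $\xi_j\in\bo\setminus\{0\}$ with $r_j=|\xi_j|\to0$. The maximum of $W$ on the compact set $\{d(x)\ge s|x|,\ |x|\ge r_j\}$ tends to $L$. For large $j$ it is attained at a point $x_j$ with $|x_j|=r_j$. Otherwise, by \eqref{eq:edge} and the claim, the set of maximum points would be both compact and open.

Rescale by $1/r_j$ and pass to a subsequence. The functions $d(r_jy)/r_j$ converge locally uniformly to a function $d_\infty$ which vanishes at some unit vector. The functions $u(r_jy)$ and $v(r_jy)$ converge to $p$-harmonic functions on $\{d_\infty>0\}$. Let $W_\infty$ be formed from these limits on $\{d_\infty(y)>s|y|\}$. Then $W_\infty\le L$, with equality at $\lim x_j/r_j$, and $W_\infty\le M/2$ where $d_\infty(y)<2s|y|$.

Hence $\{W_\infty=L\}$ is nonempty and relatively closed in $\R^n\setminus\{0\}$. It is open by the claim, whose proof applies to $W_\infty$. So it is all of $\R^n\setminus\{0\}$. This is impossible, since $d_\infty$ vanishes at a unit vector.
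\end{proof}

\begin{lem}\label{lem:uniform}
Let $\xi_0$ be a non-isolated point of $\bo$, let $x_0\in\Omega$, and let $\ep>0$. There is $r>0$ such that $|Hf(x_0)-Hg(x_0)|\le\ep$ for all continuous $f,g:\bo\to[-1,1]$ which agree outside $B(\xi_0,r)$.
\end{lem}

\begin{proof}
Let $\xi_0=0$. If the lemma fails, there are $r_j\to0$ and corresponding data with $Hf_j\to u$, $Hg_j\to v$ and $u(x_0)\ge v(x_0)+\ep$.

Let $x\in\Omega$ satisfy $d(x)\le|x|/4$, and let $\xi$ be a nearest boundary point. For large $j$ we have $f_j=g_j$ on $B(\xi,|x|/2)\cap\bo$. Lemma \ref{lem:diff} then gives $u(x)-v(x)\le C(d(x)/|x|)^\beta$. For the remaining $x$ this bound is trivial. Lemma \ref{lem:PL} now gives $u\le v$, a contradiction.
\end{proof}

\begin{thm}\label{thm:perturb}
Let $n<p<\infty$, let $\Omega\subset\R^n$ be a bounded domain, and let $E\subset\bo$ be countable. The following conditions are equivalent.
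\begin{itemize}
\item[i)] No point of $E$ is isolated in $\bo$.
\item[ii)] $\Hu f=\Hu g$ and $\Hl f=\Hl g$ for all bounded functions $f,g$ which agree on $\bo\setminus E$.
\end{itemize}
In particular, every bounded function on $\bo$ with countably many discontinuities is resolutive.
\end{thm}

\begin{proof}
If $\xi\in E$ is isolated, then $\chi_{\{\xi\}}$ is continuous and its solution is not zero. So ii) implies i).

Assume i), and write $E=\{\xi_1,\xi_2,\dots\}$. We may take $|f|,|g|\le1$. By symmetry it suffices to prove $\Hu g\le\Hu f$. Fix $x_0\in\Omega$, $\ep>0$, and a function $u$ in the upper class of $f$. The function $h(\xi)=\min(1,\liminf_{x\to\xi}u(x))$ is lower semicontinuous and $h\ge f$. Choose continuous $h_j:\bo\to[-1,1]$ increasing to $h$. By comparison, $Hh_j\le u$.

Let $r_i$ be given by Lemma \ref{lem:uniform} for $\xi_i$ and $2^{-i}\ep$. Choose continuous $\varphi_i:\bo\to[-1,1]$ with $\varphi_i(\xi_i)=1$ and $\varphi_i=-1$ outside $B(\xi_i,r_i)$. Put $g_j=\max(h_j,\varphi_1,\dots,\varphi_j)$. Adding the $\varphi_i$ one at a time, we obtain
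\[ Hg_j(x_0)\le Hh_j(x_0)+\ep\le u(x_0)+\ep . \]
The functions $Hg_j$ increase to a $p$-harmonic function whose lower boundary limits are at least $\sup_jg_j\ge g$. So $\Hu g(x_0)\le u(x_0)+\ep$. Taking the infimum over $u$ and $\ep$ proves ii).

For the last assertion, note that $f^*$ is resolutive. It differs from $f$ only at discontinuities of $f$, and these are not isolated in $\bo$.
\end{proof}

\section{Open problems}

The $C^1$ hypothesis in Theorem \ref{thm:main} ensures that every blow-up is a half-space. Tangent planes almost everywhere would not be enough for our proof, since by Theorem \ref{thm:singular} a set of surface measure zero can carry $\omega_p$.

\begin{question}
Does Theorem \ref{thm:main} hold in every bounded Lipschitz domain? Does it hold in every NTA domain?
\end{question}

Corollary \ref{cor:sets} is approximate, and Theorem \ref{thm:three} makes it exact only for the values $0$ and $1$.

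\begin{question}
Which self-dual functions are attained exactly by $\omega_p(x_0,\cdot)$ on a Borel partition of the sphere?
\end{question}

Finally, Theorem \ref{thm:perturb} settles Problem \ref{prob:two} for countable sets when $n<p<\infty$, while Theorem \ref{thm:three} shows that being $\omega_p$-null is not sufficient in general.

\begin{question}
Let $n\ge3$. Is every compact porous subset of the sphere negligible for all bounded boundary data?
\end{question}

\end{document}
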